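\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\CC}{\mathbf{C}}
\newcommand{\HHH}{\mathcal{H}}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem*{introtheorem}{Theorem~\ref{thm:main}}

\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\title[Positivity of intersections]
      {Positivity of intersections of pseudoholomorphic cycles in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
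\begin{abstract}
Pseudoholomorphic curves in an almost complex four-manifold intersect positively. We prove this for pseudoholomorphic cycles of arbitrary complementary dimensions, with arbitrary singularities, in any Lipschitz almost complex structure. The local intersection number is at least the product of the densities, equality holds iff there is no common tangent, and the difference gives a sharp bound for the order of contact. For tamed structures, positivity extends to compact proper intersections of positive dimension.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

Let $M$ be a smooth manifold of dimension $2n>0$ with a locally Lipschitz almost complex structure $J$. A \emph{$J$-holomorphic $a$-cycle} is a closed, locally integral current $S$ of dimension $2a$ whose tangent planes are complex and carry the complex orientation. Examples are properly embedded almost complex submanifolds and direct images under proper pseudoholomorphic maps. We write $\nu(S,p)$ for the density of $S$ at $p$.

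Let $S$ be a $J$-holomorphic $a$-cycle, $T$ a $J$-holomorphic $b$-cycle, and $p$ an isolated point of $\spt S\cap\spt T$. When $a+b=n$ there is a topological local intersection number $(S\cdot T)_p$. If $J$ is integrable, then $S$ and $T$ are effective analytic cycles \cite{King}, densities are multiplicities, and classically
\[
\begin{aligned}
 &a+b\le n, &&\qquad\text{(dimension inequality)}\\
 &a+b=n\ \Longrightarrow\ (S\cdot T)_p\ge\nu(S,p)\,\nu(T,p)>0;
 &&\qquad\text{(positivity)}
\end{aligned}
\]
see \cite[\S12]{Chirka} and \cite[\S12.4]{Fulton}. The problem is whether these assertions survive without integrability.

For two curves in a four-manifold, positivity was stated by Gromov \cite{Gromov} and proved by McDuff \cite{McDuff} and Micallef--White \cite{MicallefWhite}. Sikorav \cite{Sikorav} lowered the regularity required of $J$, and Ivashkovich--Shevchishin \cite{IS} reached Lipschitz structures. In higher dimensions, positivity is known for a curve and a submanifold of real codimension two; see \cite{CieliebakMohnke} and \cite[\S2.9]{Wendl}. Zhang \cite{Zhang} showed that compact connected almost complex submanifolds of dimension four and of codimension two meet in a $J$-holomorphic curve unless one contains the other. We refer to \cite[\S2]{ZhangSurvey} for a survey, which observes that the known results on isolated intersections all concern a curve and a divisor. To our knowledge the problem was open whenever $a,b\ge2$, even for submanifolds and smooth $J$.

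\subsection*{Positivity via dilation}

We prove both assertions in general. Say that $S$ and $T$ \emph{have a common tangent} at $p$ if, in a chart centered at $p$, there are $x_i\in\spt S$, $y_i\in\spt T$ and $r_i\downarrow0$ such that $x_i/r_i$ and $y_i/r_i$ have the same nonzero limit. For smooth $J$, tangent cones are unique by Bellettini \cite{Bellettini}, and the condition means that the two cones share a line.

\begin{introtheorem}
Let $S$ and $T$ be $J$-holomorphic cycles of complex dimensions $a$ and $b$, and let $p$ be an isolated point of $\spt S\cap\spt T$. Then $a+b\le n$. If $a+b=n$, the numbers $q=(S\cdot T)_p$ and $\nu_0=\nu(S,p)\nu(T,p)$ satisfy:
\begin{enumerate}
\item $q\ge\nu_0\ge1$.
\item There is a constant $C$ such that for $x\in\spt S$ and $y\in\spt T$ near $p$,
\[
 \bigl(\dist(x,p)+\dist(y,p)\bigr)^{q-\nu_0+1}\le C\dist(x,y).
\]
\item $q=\nu_0$ iff $S$ and $T$ have no common tangent at $p$.
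\end{enumerate}
\end{introtheorem}

\begin{proof}[Sketch of proof]
In general the cycles cannot be moved and have no holomorphic equations. But the diagonal of $M\times M$ is pseudoholomorphic, so the almost complex structure remains under control when we dilate $S\times T$ in the directions normal to it. Along a suitable sequence, the dilated cycles divided by their masses converge to a positive multiple of the normal space at $p$. Since dilation preserves the intersection number, this number is positive and the masses are bounded. The monotonicity formula then gives (1).

The mass bound also shows that blowups of $S\times T$ with different scales along and across the diagonal converge to analytic cycles. Their Weierstrass polynomials give (2) for every larger exponent. The exact exponent follows because power sums over the sheets of $S\times T$ are almost holomorphic, and it gives the main implication in (3).
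\end{proof}

The first half of this argument applies to arbitrary closed positive currents and to intersections of positive dimension. If the supports meet in a compact set $A$ with $\HHH^{2c+2}(A)=0$, where $c=a+b-n\ge0$, and $J$ is tamed near $A$, then the intersection class is represented by a $J$-holomorphic $c$-cycle with support exactly $A$ (Theorem~\ref{thm:proper}). This is a version for currents, in any codimension, of the statement asked for in \cite[Question~1.1]{Zhang}. We do not remove the taming hypothesis when $c>0$, nor do we parametrize the cycle by smooth manifolds as the definition of a subvariety in \cite{Zhang} requires.

Dilation along the diagonal is the deformation to the normal cone \cite[Ch.~5]{Fulton}. Its use for currents is due to Dinh--Sibony \cite{DinhSibony}, whose mass estimates rely on a K\"ahler structure. For analytic sets, the exponent in (2) is due to Tworzewski \cite{Tworzewski}, and the use of Weierstrass polynomials for such estimates appears in P{\l}oski \cite{Ploski}. Both the exponent and the Lipschitz hypothesis are sharp (Example~\ref{ex:sharp}).

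\subsection*{AI disclosure}
The proofs and the text of this paper were produced by an AI system.

\section{Preliminaries on positive currents}
\label{sec:preliminaries}

Almost complex structures are locally Lipschitz, and metrics and charts are smooth. Our reference for currents is \cite{Federer}. We write $\|W\|$ for the mass measure of $W$ and $\HHH^j$ for Hausdorff measure.

A \emph{complex $k$-plane} is a $J$-invariant subspace $P$ of real dimension $2k$ of a tangent space, with its complex orientation. Using a metric we view it as a unit $2k$-vector. If a two-form $\omega$ \emph{tames} $J$, i.e.\ $\omega(\xi,J\xi)>0$ for $\xi\ne0$, then
\begin{equation}\label{eq:tame}
 \omega^k(P)>0,
\end{equation}
because the segment from $\omega|_P$ to a positive $(1,1)$-form consists of nondegenerate forms.

A \emph{positive $k$-cycle} is a closed current of the form
\[
 W(\eta)=\int\eta(P)\,d\Gamma(P),
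\]
where $\Gamma$ is a nonnegative Radon measure on the space of complex $k$-planes. We denote the image of $\Gamma$ on the manifold by $\bar\Gamma$. Products of positive cycles are positive. By Wirtinger's theorem, the $J$-holomorphic cycles are the positive cycles that are locally integral.

Let $J_0$ and $\omega_0$ be the standard structures on $\CC^m$. The form $\Omega=\omega_0^k/k!$ has comass one and takes the value one on $J_0$-complex $k$-planes. Suppose that $|J-J_0|\le\delta$ for a sufficiently small function $\delta$. The map $(1-J_0J)/2$ intertwines $J$ and $J_0$, so every $J$-complex plane is within $O(\delta)$ of a $J_0$-complex plane. Hence a positive $k$-cycle for $J$ satisfies
\begin{equation}\label{eq:calibration}
 (1-C\delta)\,\bar\Gamma\le W\res\Omega\le\|W\|\le\bar\Gamma,
\end{equation}
where $C$ depends only on $m$. For the ball $B_r$ of radius $r$ about $0$, put
\[
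 \theta(W,r)=\frac{k!}{\pi^kr^{2k}}\,\|W\|(B_r).
\]
The next three lemmas are of a standard kind; compare \cite{Bellettini}. We include proofs because we need them for families of structures whose Lipschitz constants are not bounded.

\begin{lemma}\label{lem:monotonicity}
Let $W$ be a positive $k$-cycle on $B_{r_0}\subseteq\CC^m$ for a structure $J$ with $|J(z)-J_0|\le K|z|$. There are $C$ and $r_1\in(0,r_0)$, depending only on $m,K,r_0$, such that $e^{Cr}\theta(W,r)$ is nondecreasing for $0<r\le r_1$.
\end{lemma}

\begin{proof}
We may assume $k>0$. Let $\psi$ be the contraction of $\Omega$ with the radial vector field $z$. Then $d\psi=2k\Omega$, and $d|z|\wedge\psi$ has comass at most $|z|$. Let $\chi$ be a smooth nonincreasing function with compact support in $[0,r_1)$ that is constant near $0$. Since $W$ is closed,
\[
 2k\,W\bigl(\chi(|z|)\Omega\bigr)
 =-W\bigl(\chi'(|z|)\,d|z|\wedge\psi\bigr)
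 \le\int|\chi'(|z|)|\,|z|\,d\|W\|.
\]
Let $\chi$ tend to the indicator function of $[0,r]$. By \eqref{eq:calibration}, the nondecreasing function $f(r)=\|W\|(B_r)$ satisfies $(2k-Cr)f(r)\le rf'(r)$ for almost every $r$, and the lemma follows by integration.
\end{proof}

\begin{lemma}\label{lem:compactness}
Let $W_i$ be positive $k$-cycles for structures $J_i$ on balls exhausting $\CC^m$. Assume that $J_i\to J_0$ locally uniformly and that the masses are locally uniformly bounded. After passing to a subsequence, $W_i$ converges to a positive $k$-cycle $Z$ for $J_0$, and $\|W_i\|\to\|Z\|$. If the $W_i$ are locally integral, then $Z$ is an effective analytic cycle, and $\spt Z$ is the set of accumulation points of sequences $z_i\in\spt W_i$.
\end{lemma}

\begin{proof}
By \eqref{eq:calibration} the measures $\Gamma_i$ are locally bounded. A weak limit is carried by $J_0$-complex planes and defines $Z$. Again by \eqref{eq:calibration}, $\|W_i\|$ has the same limit as $W_i\res\Omega$, namely $Z\res\Omega=\|Z\|$.

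If the $W_i$ are locally integral, so is $Z$ by \cite[4.2.17]{Federer}, and $Z$ is analytic by King's theorem \cite{King}. Every point of $\spt Z$ is a limit of points of $\spt W_i$. For the converse we may assume $k>0$. Let $z_i\in\spt W_i$ be bounded, let $i$ be large, and put $f(r)=\|W_i\|(B_r(z_i))>0$ for $0<r<1$. For almost every $r$, the boundary of $W_i\res B_r(z_i)$ is integral of mass at most $f'(r)$. By the isoperimetric inequality \cite[4.2.10]{Federer} it bounds a current $X$ of mass at most $Cf'(r)^{2k/(2k-1)}$. As $\Omega$ is exact,
\[
 f(r)\le2\bigl(W_i\res B_r(z_i)\bigr)(\Omega)=2X(\Omega)
 \le2Cf'(r)^{2k/(2k-1)}.
\]
Thus $f(r)/r^{2k}$ has a positive lower bound independent of $i$ and $r$, and every accumulation point of the $z_i$ lies in $\spt Z$.
\end{proof}

For a positive cycle $W$ on an almost complex manifold, the \emph{density} $\nu(W,p)$ is the limit of $\theta(W,r)$ as $r\to0$, taken in a chart with $p=0$ and $J(0)=J_0$. By the two lemmas, the images of $W$ under $z\mapsto z/r$ converge along some sequence $r_i\to0$. Such a limit $Z$ is called a \emph{tangent current}. It satisfies $\theta(Z,r)=\nu(W,p)$ for all $r$.

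\begin{lemma}\label{lem:density}
The density is independent of the chart, and
\[
 \nu(S\times T,(p,p'))=\nu(S,p)\,\nu(T,p').
\]
The density of a $J$-holomorphic cycle is a positive integer on its support.
\end{lemma}

\begin{proof}
A change of chart replaces $Z$ by its image under a complex linear automorphism. This preserves the Lelong number at $0$ by Siu's invariance theorem \cite[Ch.~III, \S7]{Demailly}. Along a common sequence $r_i$, tangent currents $Z_S$ and $Z_T$ give the tangent current $Z_S\times Z_T$ of the product. Its mass measure is $\|Z_S\|\otimes\|Z_T\|$ by Wirtinger's theorem, so the product formula follows from
\[
 \nu(W,p)=\int e^{-\pi|z|^2}\,d\|Z\|.
\]
If $W$ is $J$-holomorphic and $p\in\spt W$, then $Z$ is an analytic cycle through $0$ by Lemma~\ref{lem:compactness}, and $\nu(W,p)$ is its multiplicity.
\end{proof}

\section{Dilation along the diagonal}
\label{sec:dilation}

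In this section $S$ is a positive $a$-cycle and $T$ a positive $b$-cycle on $M$. We put
\[
 k=a+b,\qquad c=k-n,\qquad A=\spt S\cap\spt T,
\]
and we assume that $c\ge0$ and that $A$ is compact.

\subsection{The dilated cycles}
\label{subsec:dilated}

Fix a Riemannian metric on $M$ and let $\pi:N\to M$ be the tangent bundle. The Levi-Civita connection splits $TN$ into a horizontal and a vertical copy of $\pi^*TM$. This gives a metric on $N$ and an almost complex structure $\widehat J=J\oplus J$. Choose a continuous positive $(1,1)$-form $\omega_M$ on $M$ and put $\widehat\omega=\omega_M\oplus\omega_M$.

The map
\[
 \Phi(y,u)=(\exp_yu,\,y)
\]
identifies a neighborhood of the zero section of $N$ with a neighborhood of the diagonal in $M\times M$. Along the zero section its derivative is $(\dot y,\dot u)\mapsto(\dot y+\dot u,\dot y)$, so $J_1=\Phi^*(J\times J)$ agrees with $\widehat J$ there.

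Let $U$ be a relatively compact open neighborhood of $A$ and write
\[
 N_t=\{(y,u)\in N\mid y\in U,\ |u|<t\}.
\]
Choose $\eps>0$ such that $\Phi$ is an embedding near the closure of $N_{3\eps}$ and $\spt(S\times T)$ does not meet the image of the part of this closure over $\partial U$. Then $S\times T$ defines a positive $k$-cycle $W$ on $(N_{3\eps},J_1)$. For $0<\mu\le1$, let $W_\mu$ and $J_\mu$ be the images of $W$ and $J_1$ under
\[
 N_{3\eps\mu}\longrightarrow N_{3\eps},\qquad(y,u)\longmapsto(y,w)=(y,u/\mu).
\]
The supports of all $W_\mu$ lie over one compact subset of $U$. They lie over any given neighborhood of $A$ once $\mu$ is small.

\begin{lemma}\label{lem:structures}
We have $d\pi\circ J_\mu=J\circ d\pi$, and $|J_\mu-\widehat J|\le K|w|$ with $K$ independent of $\mu$.
\end{lemma}

\begin{proof}
The first assertion holds because $\pi$ corresponds to the second projection of $M\times M$. The tensor $J_1-\widehat J$ is Lipschitz and vanishes on the zero section, so its norm is at most $K|u|=K\mu|w|$. The dilation preserves $\widehat J$ and acts by $1$ on horizontal vectors and by $1/\mu$ on vertical vectors. Conjugation by its derivative therefore multiplies norms by at most $1/\mu$.
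\end{proof}

Let $\tau$ be a Thom form of $N$, i.e.\ a closed $2n$-form with fiber integral one, supported in $|w|\le\eps$. For a closed $2c$-form $\eta$ defined near $A$, put
\begin{equation}\label{eq:class}
 \langle S\cdot T,\eta\rangle=W_\mu(\pi^*\eta\wedge\tau)
 \qquad\text{for small }\mu.
\end{equation}
This is the usual homological intersection, obtained by evaluating $S\times T$ against a Thom form of the diagonal. It is independent of $\mu$ because two Thom forms in a thin tube differ by the differential of a form supported in that tube. If $c=0$ and $A=\{p\}$, then $(S\cdot T)_p=\langle S\cdot T,1\rangle$.

\subsection{Limits of the dilated cycles}

Decrease $\eps$ so that, over $\overline U$, the form $\widehat\omega$ tames every linear complex structure $J'$ on a tangent space of $N$ with $|J'-\widehat J|\le3K\eps$. An oriented $2k$-plane is called \emph{admissible} if it is a complex $k$-plane for some such $J'$ with $d\pi\circ J'=J\circ d\pi$. The admissible planes form a closed set, which contains the complex $k$-planes of every $J_\mu$. By \eqref{eq:tame} and compactness, $\widehat\omega^k$ has a positive lower bound on this set.

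\begin{lemma}\label{lem:planes}
For an admissible plane $P$ we have
\[
 (\pi^*\omega_M^{c+1}\wedge\widehat\omega^{n-1})(P)\ge0.
\]
If equality holds, then $P'=d\pi(P)$ is a complex $c$-plane, and $P$ is the oriented sum of the horizontal lift of $P'$ and the vertical space.
\end{lemma}

\begin{proof}
Give $P$ the complex structure $J'$, and let $s$ be the complex rank of $d\pi|_P$. Then $\pi^*\omega_M|_P=\sum_{l=1}^s\sqrt{-1}\,\zeta_l\wedge\bar\zeta_l$ for independent complex linear forms $\zeta_l$. The expression in the lemma is a sum over the sets of $c+1$ of these forms. Each term is a positive multiple of the value of $\widehat\omega^{n-1}$ on their common kernel, which is positive by \eqref{eq:tame}. So the sum is nonnegative, and it vanishes only if $s\le c$. In that case $P$ contains the vertical space and $s=c$, since $k=n+c$. The structures $J'$ and $\widehat J$ give the vertical space the same orientation because $\widehat\omega$ tames both.
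\end{proof}

For a current $R$ on $U$ we define $\pi^*R$ by $(\pi^*R)(\phi)=R(\pi_*\phi)$, where $\pi_*\phi$ is the fiber integral of $\phi$. In the K\"ahler case, the next result corresponds to the tangent currents of minimal horizontal dimension in \cite{DinhSibony}.

\begin{proposition}\label{prop:limit}
Assume that $\HHH^{2c+2}(A)=0$. Let $\mu_i\to0$ and $t_i>0$ be such that $\|W_{\mu_i}\|(N_{2\eps})/t_i$ is bounded. After passing to a subsequence, $W_{\mu_i}/t_i$ converges on $N_{2\eps}$ to $\pi^*R$, where $R$ is a positive $c$-cycle supported in $A$. For every closed $2c$-form $\eta$ near $A$,
\begin{equation}\label{eq:limit-class}
 R(\eta)=\lim_{i\to\infty}\langle S\cdot T,\eta\rangle/t_i.
\end{equation}
If $R=0$, then $\|W_{\mu_i}\|(N_\eps)/t_i\to0$.
\end{proposition}

\begin{proof}
Let $\Gamma_i$ represent $W_{\mu_i}/t_i$ on $N_{2\eps}$. The lower bound for $\widehat\omega^k$ shows that the $\Gamma_i$ have bounded total mass. Pass to a weak limit $\Gamma$. It is carried by admissible planes over $A$ and represents the closed current $V=\lim W_{\mu_i}/t_i$.

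Let $\psi$ be a smooth $(2n-2)$-form with compact support in $N_{2\eps}$. The direct image of $V\res\psi$ under $\pi$ is a normal current of dimension $2c+2$ supported in $A$, so it is zero by the support theorem \cite[4.1.20]{Federer}. Thus $V(\pi^*\eta\wedge\psi)=0$ for all $(2c+2)$-forms $\eta$. As $V$ has finite mass, this extends to continuous $\eta$ and $\psi$. Take $\eta=\omega_M^{c+1}$ and $\psi=\chi\widehat\omega^{n-1}$ for cutoff functions $\chi\ge0$. We find that equality holds in Lemma~\ref{lem:planes} for $\Gamma$-almost every $P$.

Choose local real coordinates $v$ on $M$ and orthonormal fiber coordinates $w$. By the preceding paragraph, $V$ annihilates every form with more than $2c$ factors $dv_l$. The other terms of a test form have the shape $f\,dv_I\wedge\vol_w$ with $|I|=2c$. If such a term has fiber integral zero, the Poincar\'e lemma with compact supports gives $f\vol_w=d_w\xi$ for a compactly supported form $\xi$ in the $dw_l$. The term then differs from $d(dv_I\wedge\xi)$ by a form with $2c+1$ factors $dv_l$, so $V$ annihilates it too. By a partition of unity on $M$, it follows that $V=\pi^*R$ for a current $R$ supported in $A$.

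We have $R(\eta)=V(\pi^*\eta\wedge\tau)$. Hence $R$ is closed, and \eqref{eq:class} gives \eqref{eq:limit-class}. We may also compute $R$ with $g(|w|)$ times the vertical volume form in place of $\tau$, where $g\ge0$ is supported in $[0,\eps]$ and has fiber integral one. Lemma~\ref{lem:planes} then gives
\[
 R(\eta)=\int\eta(P')\,g(|w|)\,d\Gamma(P),
\]
so $R$ is positive. Finally, if $R=0$, then $V\res\widehat\omega^k=0$ and hence $\Gamma=0$. The last assertion follows because the sets $N_\eps\cap\spt W_{\mu_i}$ lie in one compact subset of $N_{2\eps}$.
\end{proof}

\subsection{Proper intersections}

\begin{proposition}\label{prop:mass}
Assume that $\HHH^{2c+2}(A)=0$. If $c>0$, assume also that a symplectic form $\omega$ tames $J$ near $A$. Then $\|W_\mu\|(N_{2\eps})$ is bounded for $0<\mu\le1$.
\end{proposition}

\begin{proof}
Put $F(\mu)=\|W_\mu\|(N_\eps)$. Fiberwise multiplication by a number in $[1,2]$ multiplies the mass of a $2k$-dimensional current by at most $4^k$. In particular,
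\begin{equation}\label{eq:doubling}
 \|W_\mu\|(N_{2\eps})\le4^kF(2\mu)\qquad\text{for }\mu\le1/2,
\end{equation}
and it suffices to bound $F$ on the powers of $1/2$. If this fails, the successive record values give a sequence $\mu_i\to0$ with
\[
 F(2\mu_i)\le F(\mu_i)\longrightarrow\infty.
\]
By \eqref{eq:doubling} we can apply Proposition~\ref{prop:limit} with $t_i=F(\mu_i)$. Its last assertion shows that $R\ne0$. Hence $R(\omega^c)>0$ by \eqref{eq:tame}, where $\omega^c$ means $1$ if $c=0$. But $t_i\to\infty$, so \eqref{eq:limit-class} gives $R(\omega^c)=0$, a contradiction.
\end{proof}

\begin{theorem}\label{thm:proper}
Let $S$ be a positive $a$-cycle and $T$ a positive $b$-cycle on $M$ with $c=a+b-n\ge0$. Assume that $A=\spt S\cap\spt T$ is compact and $\HHH^{2c+2}(A)=0$. If $c>0$, assume that a symplectic form tames $J$ near $A$. Then there is a positive $c$-cycle $R$ supported in $A$ such that $R(\eta)=\langle S\cdot T,\eta\rangle$ for every closed $2c$-form $\eta$ near $A$, and
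\[
 \nu(R,p)\ge\nu(S,p)\,\nu(T,p)\qquad\text{for all }p\in A.
\]
If $S$ and $T$ are $J$-holomorphic, then so is $R$, and $\spt R=A$.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:mass} we can apply Proposition~\ref{prop:limit} with $t_i=1$. This gives a positive cycle $R$ in the required class with $W_{\mu_i}\to V=\pi^*R$.

Let $p\in A$ and choose a chart with $p=0$ and $J(0)=J_0$. In the induced coordinates $z=(v,w)\in\CC^{2n}$ on $N$, the Lipschitz structure $\widehat J$ equals $J_0$ at the origin. By Lemma~\ref{lem:structures},
\begin{equation}\label{eq:uniform}
 |J_\mu(z)-J_0|\le K'|z|
\end{equation}
on a ball about $0$, where $K'$ and the ball are independent of $\mu$. Since $W_\mu$ is just $S\times T$ in another chart, Lemma~\ref{lem:density} shows that its density at $0$ is $\nu_0=\nu(S,p)\nu(T,p)$. For small $r$, Lemma~\ref{lem:monotonicity} and \eqref{eq:calibration} give
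\[
 \nu_0\,\pi^kr^{2k}/k!\le e^{Cr}\,(W_\mu\res\Omega)(B_r)
\]
with $C$ independent of $\mu$. Near $0$ the measures $W_{\mu_i}\res\Omega$ are nonnegative and converge to $V\res\Omega\le\|V\|$. Hence
\[
 \nu_0\,\pi^kr^{2k}/k!\le e^{Cr}\,\|V\|(\overline B_r).
\]
In these coordinates $V=R\times[\CC^n]$ near $0$, which has density $\nu(R,p)$ by Lemma~\ref{lem:density}. Letting $r\to0$ gives $\nu(R,p)\ge\nu_0$.

If $S$ and $T$ are $J$-holomorphic, then $V$ is locally integral by \cite[4.2.17]{Federer}. Almost every slice of $V$ by $w$ is then rectifiable with integer multiplicities \cite[4.3.6]{Federer}. These slices are copies of $R$, so $R$ is $J$-holomorphic. Finally $\nu(R,p)\ge1$ for every $p\in A$ by Lemma~\ref{lem:density}, so $\spt R=A$.
\end{proof}

\section{The order of contact}
\label{sec:contact}

Let now $S$ and $T$ be $J$-holomorphic with $a+b=n$. We assume that $M$ is a ball in $\CC^n$, that $J(0)=J_0$, and that $A=\{0\}$. Put
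\[
 q=(S\cdot T)_0,\qquad\nu_0=\nu(S,0)\,\nu(T,0).
\]
The cycle $R$ of Theorem~\ref{thm:proper} is $q$ times the point $0$. Thus $q\ge\nu_0\ge1$ are integers, and we set
\[
 \gamma=1/(q-\nu_0+1)\in(0,1].
\]

\subsection{Blowups with two scales}

Use the Euclidean metric in \S\ref{subsec:dilated}. Then $W$ is the cycle $S\times T$ on $U\times B_{3\eps}$, written in the coordinates $v=y$ and $u=x-y$. The projection $u$ is proper on $\spt W$ and vanishes there only at the origin. By the constancy theorem and \eqref{eq:class}, it maps $W$ to $q[B_{3\eps}]$.

For $0<\lambda\le r$, let $W_{r,\lambda}$ be the image of $W$ under $(v,u)\mapsto(v/r,u/\lambda)$. We write $z=(v,w)$ for the coordinates on the target. Near the origin, $W_{r,\lambda}$ is the image of $W_{\lambda/r}$ under $z\mapsto z/r$. By \eqref{eq:uniform}, Lemma~\ref{lem:monotonicity} and Proposition~\ref{prop:mass}, there are $C$ and $r_1$, independent of $r$ and $\lambda$, such that on $B_{r_1/r}$ the cycle $W_{r,\lambda}$ is holomorphic for a structure $J_{r,\lambda}$ with
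\begin{equation}\label{eq:two-scales}
 |J_{r,\lambda}(z)-J_0|\le Cr|z|,\qquad
 e^{-Crt}\nu_0\le\theta(W_{r,\lambda},t)\le C
 \quad(t\le r_1/r).
\end{equation}
For $0<\lambda\le\eps$ put
\[
 \rho(\lambda)=\max\bigl(\{\lambda\}\cup
 \{\,|v|\mid(v,u)\in\spt W,\ |u|\le\lambda\,\}\bigr).
\]
This function is nondecreasing and tends to $0$ with $\lambda$. Our aim is to show that $\rho(\lambda)=O(\lambda^\gamma)$. Let $B$ be the unit ball in the $w$-space. Over $B$, the support of $W_{\rho(\lambda),\lambda}$ lies in $|v|\le1$.

\begin{lemma}\label{lem:weierstrass}
Let $\lambda_i\to0$ and $W_i=W_{\rho(\lambda_i),\lambda_i}$. A subsequence converges as in Lemma~\ref{lem:compactness} to an effective analytic cycle $Z$. Over $B$, the cycle $Z$ is a branched covering of degree $q$, and
\[
 |v|\le2^{q+1}|w|^\gamma\qquad\text{for }(v,w)\in\spt Z,\ w\in B.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:two-scales}, Lemma~\ref{lem:compactness} applies and $Z$ has multiplicity at least $\nu_0$ at the origin. Over $B$ its support lies in $|v|\le1$. So its projection to $B$ is proper, hence finite, and has degree $q$ because this holds for the $W_i$.

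We claim that the fiber over $w=0$ consists of the origin. Suppose that it contains $(v_0,0)$ with $v_0\ne0$. Choose small balls $D\not\ni0$ about $v_0$ and $B'$ about $0$ such that $\spt Z$ misses $\partial D\times\overline{B'}$. The part of $Z$ in $D\times B'$ has positive degree over $B'$. For large $i$ the support of $W_i$ also misses $\partial D\times\overline{B'}$, so the part of $W_i$ in $D\times B'$ projects properly to a nonzero multiple of $[B']$. Thus $\spt W_i$ meets $D\times\{0\}$, contrary to $A=\{0\}$.

Let $\ell$ be a complex linear form of norm one on the $v$-space, and let
\[
 Q(t,w)=\prod_{(v,w)\in Z}\bigl(t-\ell(v)\bigr)
       =t^q+\sum_{j=1}^qf_j(w)\,t^{q-j},
\]
where the points of a fiber are counted with multiplicities. The $f_j$ are holomorphic on $B$ and bounded by $2^q$, and they vanish at $0$ by the claim. The divisor of $Q$ is the direct image of $Z$ under the finite map $(\ell,w)$. Direct images do not decrease Lelong numbers \cite[Ch.~III, \S9]{Demailly}, so $\ord_0Q\ge\nu_0$. Hence
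\[
 \ord_0f_j\ge\max(1,\,j-q+\nu_0)\ge j\gamma;
\]
for the last inequality consider $j\le1/\gamma$ and $j\ge1/\gamma$ separately. The Schwarz lemma gives $|f_j(w)|\le2^q|w|^{j\gamma}$. Every root of $Q(\,\cdot\,,w)$ has modulus at most $2\max_j|f_j(w)|^{1/j}\le2^{q+1}|w|^\gamma$. As $\ell$ is arbitrary, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:almost-sharp}
We have $\rho(\lambda)=O(\lambda^\beta)$ for every $\beta\in(0,\gamma)$.
\end{lemma}

\begin{proof}
Choose $s\in(0,1)$ with $2^{q+1}s^\gamma<s^\beta$. It suffices to show that $\rho(s\lambda)\le s^\beta\rho(\lambda)$ for all small $\lambda$. Suppose that this fails along $\lambda_i\to0$. Since $s\lambda_i\le s^\beta\rho(\lambda_i)$, the support of $W_i$ then contains a point with $|w|\le s$ and $s^\beta\le|v|\le1$. The same holds for $Z$, which contradicts Lemma~\ref{lem:weierstrass}.
\end{proof}

\subsection{Power sums}

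Fix a complex linear form $\ell$ in $v$ and an integer $j\ge1$. For a test function $g$ on $B$ and small $\lambda$, put $r=\rho(\lambda)$ and
\begin{equation}\label{eq:power-sum}
 \sigma_\lambda(g)
 =\lambda^{-2n}\,W\bigl(\ell^jg(u/\lambda)\vol_u\bigr)
 =r^j\,W_{r,\lambda}\bigl(\ell^jg(w)\vol_w\bigr).
\end{equation}
For $J=J_0$ this is the integral of $g$ against a holomorphic function, the sum of $\ell^j$ over the fiber of $W$ at $u=\lambda w$. The next lemma controls the analogues of its Taylor coefficients. Let $\chi$ be a radial test function on $B$ with integral one, and let $\partial^\alpha$ denote the derivative in the holomorphic variables $w_l$ with multi-index $\alpha$.

\begin{lemma}\label{lem:power-sums}
We have $\sigma_\lambda(\partial^\alpha\chi)=O(\lambda^{j\gamma})$ for every $\alpha$.
\end{lemma}

\begin{proof}
We first show that for fixed $g$,
\begin{equation}\label{eq:dbar}
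 \sigma_\lambda(g)=O(r^j),\qquad
 \sigma_\lambda(\partial g/\partial\bar w_l)=O(r^{j+1}).
\end{equation}
The first estimate follows from the mass bound in \eqref{eq:two-scales}. For the second, write $(\partial g/\partial\bar w_l)\vol_w=d(g\psi_l)$ with a constant form $\psi_l$ of type $(n,n-1)$. As $W_{r,\lambda}$ is closed and proper over $B$,
\[
 W_{r,\lambda}\bigl(\ell^j\,d(g\psi_l)\bigr)
 =-W_{r,\lambda}\bigl(j\ell^{j-1}g\,d\ell\wedge\psi_l\bigr).
\]
The form $d\ell\wedge\psi_l$ has type $(n+1,n-1)$ and so vanishes on $J_0$-complex $n$-planes. By \eqref{eq:two-scales} it is $O(r)$ on the tangent planes of $W_{r,\lambda}$ over $B$. This proves \eqref{eq:dbar}.

Now let $g=\partial^\alpha\chi$ and $h(\lambda)=\sigma_\lambda(g)$. With $E=\sum_lw_l\,\partial/\partial w_l$, differentiation of the middle term of \eqref{eq:power-sum} gives
\[
 \lambda h'(\lambda)=-\sigma_\lambda(2ng+Eg+\bar Eg).
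\]
Since $\chi$ is radial, $Eg-\bar Eg=-|\alpha|g$, and therefore
\[
 2ng+Eg+\bar Eg=-|\alpha|g+2\sum_l\frac{\partial(\bar w_lg)}{\partial\bar w_l}.
\]
By \eqref{eq:dbar} and Lemma~\ref{lem:almost-sharp}, for every $\beta\in(0,\gamma)$ we obtain
\[
 h(\lambda)=O(\lambda^{j\beta}),\qquad
 \bigl(\lambda^{-|\alpha|}h(\lambda)\bigr)'
 =O\bigl(\lambda^{(j+1)\beta-|\alpha|-1}\bigr).
\]
Choose $\beta$ so that $(j+1)\beta>j\gamma$. If $|\alpha|<j\gamma$, we may also assume that $|\alpha|<j\beta$. Then $\lambda^{-|\alpha|}h(\lambda)\to0$, and integration from $0$ gives $h(\lambda)=O(\lambda^{(j+1)\beta})$. If $|\alpha|\ge j\gamma$, integration from a fixed $\lambda_0$ gives
\[
 |\lambda^{-|\alpha|}h(\lambda)|
 \le C+C\lambda^{j\gamma-|\alpha|}
 \int_0^{\lambda_0}t^{(j+1)\beta-j\gamma-1}\,dt,
\]
where the integral is finite. In both cases $h(\lambda)=O(\lambda^{j\gamma})$.
\end{proof}

\begin{proposition}\label{prop:sharp}
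We have $\rho(\lambda)=O(\lambda^\gamma)$.
\end{proposition}

\begin{proof}
Otherwise $\varphi(\lambda)=\rho(\lambda)/\lambda^\gamma$ is unbounded on the powers of $1/2$, and there is a sequence $\lambda_i\to0$ with
\[
 \varphi(\lambda_i)\le\varphi(\lambda_i/2)\longrightarrow\infty.
\]
Put $r_i=\rho(\lambda_i)$. Then $r_i/\lambda_i^\gamma\to\infty$, and $\rho(\lambda_i/2)\ge r_i/2>\lambda_i/2$ for large $i$. So the limit $Z$ of Lemma~\ref{lem:weierstrass} contains a point with $|w|\le1/2$ and $|v|\ge1/2$.

On the other hand, let $H_j(w)$ be the sum of $\ell^j$ over the fiber of $Z$ at $w$. This is a holomorphic function on $B$. By the mean value property, \eqref{eq:power-sum} and Lemma~\ref{lem:power-sums},
\[
 (-1)^{|\alpha|}\partial^\alpha H_j(0)
 =\int_BH_j\,\partial^\alpha\chi\,\vol_w
 =\lim_{i\to\infty}r_i^{-j}\sigma_{\lambda_i}(\partial^\alpha\chi)=0
\]
for every $\alpha$. Thus all power sums $H_j$ vanish, and Newton's identities show that $\ell=0$ on $\spt Z$ over $B$. This holds for every $\ell$, a contradiction.
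\end{proof}

\begin{theorem}\label{thm:main}
Let $S$ and $T$ be $J$-holomorphic cycles of complex dimensions $a$ and $b$, and let $p$ be an isolated point of $\spt S\cap\spt T$. Then $a+b\le n$. If $a+b=n$, the numbers $q=(S\cdot T)_p$ and $\nu_0=\nu(S,p)\nu(T,p)$ satisfy:
\begin{enumerate}
\item $q\ge\nu_0\ge1$.
\item There is a constant $C$ such that for $x\in\spt S$ and $y\in\spt T$ near $p$,
\[
 \bigl(\dist(x,p)+\dist(y,p)\bigr)^{q-\nu_0+1}\le C\dist(x,y).
\]
\item $q=\nu_0$ iff $S$ and $T$ have no common tangent at $p$.
\end{enumerate}
\end{theorem}

\begin{proof}
Replace $M$ by a coordinate ball with $p=0$ and $J(0)=J_0$, so small that $\omega_0$ tames $J$ and the supports meet only at $0$. If $c=a+b-n>0$, Theorem~\ref{thm:proper} gives an integral current of dimension $2c$ whose support is a point, which is impossible. So $a+b\le n$.

Let $a+b=n$. Assertion (1) was derived from Theorem~\ref{thm:proper} at the start of this section. Proposition~\ref{prop:sharp} gives $|y|\le C|x-y|^\gamma$, and (2) follows because $|x|\le|y|+|x-y|$ and $\gamma\le1$.

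By compactness of the unit sphere, there is no common tangent iff $|x|+|y|\le C|x-y|$ for $x\in\spt S$ and $y\in\spt T$ near $0$. If $q=\nu_0$, this is (2). Conversely, assume this inequality, and let $Z=\lim W_{\lambda_i,\lambda_i}$ be a tangent current of $W$. It is an analytic cycle of multiplicity $\nu_0$ at the origin. Over $B$, the supports of $Z$ and of $W_{\lambda_i,\lambda_i}$ for large $i$ lie in $|v|\le C|w|$. Hence the projection $w$ has local degree $q$ on $Z$ at the origin, and its kernel meets the tangent cone of $Z$ only in $0$. The local degree of such a projection is the multiplicity \cite[\S11]{Chirka}, so $q=\nu_0$.
\end{proof}

\begin{remark}
For submanifolds we have $\nu_0=1$. So an isolated intersection of almost complex submanifolds of complementary dimensions counts positively, and it counts once iff it is transverse. Applied to a graph and the diagonal, this shows that an isolated fixed point of a pseudoholomorphic self-map has positive index, equal to one iff the fixed point is nondegenerate.

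If $M$ is compact and $S,T$ are $J$-holomorphic cycles of complementary dimensions with $\HHH^2(A)=0$, then Theorem~\ref{thm:proper} shows that $A$ is finite and gives the B\'ezout inequality
\[
 \sum_{p\in A}\nu(S,p)\,\nu(T,p)\le[S]\cdot[T].
\]
No taming form is needed here.
\end{remark}

\begin{example}\label{ex:sharp}
Let $(s,t)$ be the coordinates on $\CC^2$, and let $S=\{t=0\}$. For $J=J_0$ and integers $e,\nu_0\ge1$, let $T$ be the curve $\{t=s^e\}$ plus $\nu_0-1$ times the line $\{s=0\}$. Then $q=e+\nu_0-1$ and the order of contact is $e$. So the exponent in Theorem~\ref{thm:main} is optimal for all values of $q$ and $\nu_0$.

Next, let $m\ge1$ and $\kappa=2m/(2m+1)$, and let $J$ be the structure whose $(1,0)$-forms are spanned by
\[
 ds,\qquad dt-(m+1)|t|^\kappa\,d\bar s.
\]
It is H\"older continuous with exponent $\kappa$. Both forms restrict to multiples of $ds$ on $S$ and on the graph $T=\{t=s^m\bar s^{m+1}\}$, so these are $J$-holomorphic curves oriented by $s$. They meet only at the origin, with intersection number $-1$. Thus the Lipschitz hypothesis cannot be replaced by any H\"older condition with exponent below one. The failure of unique continuation in this range was observed in \cite{IS}.
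\end{example}

\begin{thebibliography}{99}

\bibitem{Bellettini}
C.~Bellettini, \emph{Uniqueness of tangent cones to positive-$(p,p)$ integral cycles}, Duke Math. J. \textbf{163} (2014), 705--732.

\bibitem{Chirka}
E.~M.~Chirka, \emph{Complex analytic sets}, Kluwer, 1989.

\bibitem{CieliebakMohnke}
K.~Cieliebak and K.~Mohnke, \emph{Symplectic hypersurfaces and transversality in Gromov--Witten theory}, J. Symplectic Geom. \textbf{5} (2007), 281--356.

\bibitem{Demailly}
J.-P.~Demailly, \emph{Complex analytic and differential geometry}, online book, 2012.

\bibitem{DinhSibony}
T.-C.~Dinh and N.~Sibony, \emph{Density of positive closed currents, a theory of non-generic intersections}, J. Algebraic Geom. \textbf{27} (2018), 497--551.

\bibitem{Federer}
H.~Federer, \emph{Geometric measure theory}, Springer, 1969.

\bibitem{Fulton}
W.~Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

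\bibitem{Gromov}
M.~Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. \textbf{82} (1985), 307--347.

\bibitem{IS}
S.~Ivashkovich and V.~Shevchishin, \emph{Local properties of $J$-complex curves in Lipschitz-continuous structures}, Math. Z. \textbf{268} (2011), 1159--1210.

\bibitem{King}
J.~R.~King, \emph{The currents defined by analytic varieties}, Acta Math. \textbf{127} (1971), 185--220.

\bibitem{McDuff}
D.~McDuff, \emph{The local behaviour of holomorphic curves in almost complex $4$-manifolds}, J. Differential Geom. \textbf{34} (1991), 143--164.

\bibitem{MicallefWhite}
M.~J.~Micallef and B.~White, \emph{The structure of branch points in minimal surfaces and in pseudoholomorphic curves}, Ann. of Math. \textbf{141} (1995), 35--85.

\bibitem{Ploski}
A.~P{\l}oski, \emph{Multiplicity and the {\L}ojasiewicz exponent}, Banach Center Publ. \textbf{20} (1988), 353--364.

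\bibitem{Sikorav}
J.-C.~Sikorav, \emph{Singularities of $J$-holomorphic curves}, Math. Z. \textbf{226} (1997), 359--373.

\bibitem{Tworzewski}
P.~Tworzewski, \emph{Isolated intersection multiplicity and regular separation of analytic sets}, Ann. Polon. Math. \textbf{58} (1993), 213--219.

\bibitem{Wendl}
C.~Wendl, \emph{Lectures on holomorphic curves in symplectic and contact geometry}, arXiv:1011.1690.

\bibitem{Zhang}
W.~Zhang, \emph{Intersection of almost complex submanifolds}, Camb. J. Math. \textbf{6} (2018), 451--496; arXiv:1707.08253.

\bibitem{ZhangSurvey}
W.~Zhang, \emph{From smooth to almost complex}, arXiv:2010.03858.

\end{thebibliography}

\end{document}
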